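# Universality of the maximal current phase of boundary driven exclusion processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study asymmetric exclusion processes with finite range jumps on a segment, driven by reservoirs in the maximal current phase. No formula is known for their stationary states. We prove that the fluctuations of the integrated density converge to the sum of a Brownian motion and an independent Brownian excursion, and that the current equals $1/4+3/(8N)+o(1/N)$, independently of the jump rates and of the reservoir densities. As a consequence, the information content of the stationary state has no fluctuations of order $\sqrt N$.

## 1. Introduction

A driven lattice gas placed between two reservoirs reaches a non-equilibrium stationary state with long range correlations. Our knowledge of the fine structure of such states comes from a few solvable models. Bernardin, Gonçalves and Landim [BGL] computed the entropy function of the totally asymmetric simple exclusion process (TASEP) and found the maximal current phase to be exceptional. They related this to the non-Gaussian density fluctuations discovered by Derrida, Enaud and Lebowitz [DEL], and they asked about other asymmetric systems. In this paper we determine the density fluctuations in this phase for systems with no known exact solution.

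Let $p:\mathbb Z\setminus\{0\}\to[0,\infty)$ vanish for $|z|>R$ and satisfy
$$p(z)+p(-z)>0\quad(1\le z\le R),\qquad \sum_z zp(z)=1. \tag{1.1}$$
The second condition fixes the unit of time. The configurations are $\eta\in\{0,1\}^{\{1,\dots,N\}}$. We put $\eta_x=\rho_-$ for $x\le0$ and $\eta_x=\rho_+$ for $x>N$, where $0<\rho_\pm<1$ are the reservoir densities. The generator is
$$L=\sum_{x,y\in\mathbb Z}p(y-x)L^{x,y},\qquad L^{x,y}f(\eta)=\eta_x(1-\eta_y)\,[f(\eta^{x,y})-f(\eta)].$$
Here $\eta^{x,y}$ is obtained by emptying $x$ and filling $y$, the reservoir sites being left unchanged. Denote by $\mu_N$ the stationary state and by $J_N$ the stationary current. The TASEP corresponds to $R=1$, $p(1)=1$, and its generator is denoted by $L_0$. The maximal current phase is the region $\rho_->1/2>\rho_+$.

The phase diagram and the leading order of the entropy are known for general $p$ by the work of Bahadoran [B1, B2]. Krug [K] predicted that the maximal current phase has universal boundary layers, with a density excess of order $x^{-1/2}$ at distance $x$ from a reservoir; see also [HKPS]. Barraquand and Le Doussal [BLD] placed the law of [DEL] in a family of stationary states expected to be common to the whole KPZ class. These predictions have been confirmed for nearest neighbor jumps, by means of exact formulas [DEHP, DEL, BW, BWW, BZ].

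We prove the following for every $p$ satisfying (1.1), throughout the maximal current phase.

- The fluctuations of the density are those of [DEL], and the mean profile has the predicted square root boundary layers (Theorem 2.2).
- The finite size correction to the current is universal (Theorem 2.2).
- The variable $-\log\mu_N(\eta)$ equals $N\log2+o(\sqrt N)$ in mean (Theorem 2.3).

The main difficulty is that the entropy production is of order one, so that $\mu_N$ is not a small perturbation of an equilibrium state. We first prove an a priori bound on the height function which holds up to the reservoirs. It allows us to bound the true dynamics, from above and from below, by dynamics whose reservoirs are close to $1/2$. We then compare the latter with the TASEP, by analytic continuation along the segment joining $L_0$ to $L$.

Comparisons with the TASEP through a sector condition [V] were introduced on $\mathbb Z$ by Quastel and Valkó [QV] and, together with the duality (3.6), by Quastel and Sarkar [QS]. We borrow this starting point but use none of their estimates. Lemma 3.1 is a version of the approximate monotonicity of [BM, ACH]. Lemma 3.3 follows Davies' method [Da], and Lemma 4.1 adapts the touching argument for viscosity solutions.

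The proof uses attractiveness and the fact that the flux is $\rho(1-\rho)$. We do not treat other fluxes, and we do not identify the exact order of the entropy correction.

The results are stated in Section 2. Section 3 collects the tools, and Section 4 contains the proofs. The comparison with the TASEP is established in Section 5. Four lemmas are proved in the Appendices.

## 2. Maximal current phase

The densities $\rho_\pm$ may depend on $N$, but they stay in a fixed compact subset of $(0,1)$. Constants $c,C$ may depend on this set and on $p$.

### 2.1. Boundary layers

**Proposition 2.1.** *If $\rho_-\ge1/2\ge\rho_+$, then for $0\le x<x+n\le N$,*
$$E_{\mu_N}\Big[\max_{k\le n}\Big|\sum_{y=x+1}^{x+k}(\eta_y-\tfrac12)\Big|\Big]\le C\sqrt n .$$

### 2.2. Current and fluctuations

Assume that
$$\sqrt N(\rho_--\tfrac12)\to\infty,\qquad \sqrt N(\tfrac12-\rho_+)\to\infty. \tag{2.1}$$
This includes all fixed densities in the maximal current phase. Let $B$ be a standard Brownian motion and $\mathbf e$ an independent standard Brownian excursion on $[0,1]$.

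**Theorem 2.2.** *Under (1.1) and (2.1),*
$$J_N=\frac14+\frac3{8N}+o\Big(\frac1N\Big).$$
*Moreover, under $\mu_N$ and after linear interpolation,*
$$\Big(\frac1{\sqrt N}\sum_{y\le xN}(\eta_y-\tfrac12)\Big)_{0\le x\le1}\ \Longrightarrow\ \frac{B+\mathbf e}{2\sqrt2}\qquad\text{in }C[0,1],$$
*and all moments of the supremum norm are bounded. In particular, the mean of the left side converges to $\sqrt{x(1-x)/\pi}$.*

### 2.3. Consequences

The Gaussian variance given in [BGL] for the entropy fluctuations vanishes at density $1/2$. The next result shows that the fluctuations of order $\sqrt N$ are indeed absent, for every $p$.

**Theorem 2.3.** *Under (1.1) and (2.1),*
$$E_{\mu_N}\big|-\log\mu_N(\eta)-N\log2\big|=o(\sqrt N).$$
*In particular, the Gibbs–Shannon entropy of $\mu_N$ is $N\log2-o(\sqrt N)$.*

## 3. Height functions

### 3.1. A maximum principle

A height function is a map $h:\{0,\dots,N\}\to\mathbb Z$ with $h(0)$ even and $h(x)-h(x-1)=1-2\eta_x$. We interpolate it linearly. The height $h(x)$ increases by $2$ when a particle crosses the bond $(x,x+1)$ to the right, and decreases by $2$ when a particle crosses it to the left. In comparison arguments we freely add real constants to $h$. Set
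$$\tilde h_t=h_t-t/2,\qquad X_T(x)=N^{-1/2}\,\tilde h_{TN^{3/2}}(xN),\qquad j_N=2N(J_N-\tfrac14).$$
In the stationary state, $X_T(x)-X_0(x)$ has mean $j_NT$.

All processes with kernel $p$, including those on $\mathbb Z$, are built from the same Poisson clocks. Each ring carries a uniform variable, and a reservoir site counts as occupied if this variable is less than its density. This coupling preserves the order of configurations. Hence $\mu_N$ increases with $\rho_\pm$ and lies between the Bernoulli measures $\nu_{\rho_+}$ and $\nu_{\rho_-}$. Computing the current at the opposite end shows that $J_N$ increases with $\rho_-$ and decreases with $\rho_+$. Thus $j_N\ge0$ if $\rho_-\ge1/2\ge\rho_+$.

The order of the heights is preserved up to a small error.

**Lemma 3.1.** *Let $h,h'$ be coupled processes with $h_0\le h'_0$ on an interval $I$ of length $n\ge1$. Suppose that either*

*(a) $I=[0,N]$, $\rho_-\le\rho'_-$, $\rho_+\ge\rho'_+$, and $\sigma=\infty$; or*

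*(b) $\sigma$ is the first time at which $h>h'$ at an endpoint of $I$.*

*Then*
$$P\Big(\sup_{s\le t\wedge\sigma}\max_I(h_s-h'_s)\ge k\Big)\le C(n+t)e^{-ck}.$$

The proof is in Appendix A. By (a), each of our dynamics is a contraction in the supremum norm, up to logarithmic errors.

### 3.2. A reference measure

Let $\varphi_\pm=\log[\rho_\pm/(1-\rho_\pm)]$ and $\kappa=\rho_+-\rho_-$, and put
$$m(h)=2^{-N}N^{-1/2}\exp\{\tfrac12\varphi_-h(0)-\tfrac12\varphi_+h(N)\}.$$
Inner products and adjoints refer to $\ell^2(m)$. Inspection of the rates gives $(L^{x,y})^*=L^{y,x}+\eta_y-\eta_x$. Therefore
$$L^*=\hat L+\kappa, \tag{3.1}$$
where $\hat L$ is the Markov generator with kernel $p(-\,\cdot)$.

Let $h^x$ be $h$ flipped at $x$ if $x$ is a local extremum, and $h^x=h$ otherwise. The endpoints $0$ and $N$ are always extrema. Put $\nabla_xf(h)=f(h^x)-f(h)$. We view $\nabla f$ as a function of $(x,h)$, with $\|\nabla f\|^2=\sum_x\|\nabla_xf\|^2$. By (1.1) and (3.1),
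$$\operatorname{Re}\langle f,(L-\kappa/2)f\rangle\le-c\|\nabla f\|^2 . \tag{3.2}$$

Call $(x',h')$ a neighbor of $(x,h)$ if $|x'-x|\le4R$ and $h'$ is obtained from $h$ by flips within distance $4R$ of $x$. The letter $\mathcal K$ denotes a sufficiently large constant times the sum over neighbors. It is a bounded operator. For $V=L-L_0$ we have the sector bound
$$|\langle f,Vg\rangle|\le\langle|\nabla f|,\mathcal K|\nabla g|\rangle . \tag{3.3}$$
To see this, write $V=\sum p(y-x)W^{x,y}$, where
$$W^{x,y}=L^{x,y}-\sum_{z=x}^{y-1}L^{z,z+1}\quad(x<y),\qquad W^{x,y}=L^{x,y}+\sum_{z=y}^{x-1}L^{z,z+1}\quad(x>y).$$
Both $W^{x,y}$ and its adjoint annihilate constants. They act within the orbits of the flips located between $x$ and $y$, and these orbits have bounded size. On each orbit we may therefore subtract constants from $f$ and $g$, which gives (3.3).

We say that the system has *$u$-reservoirs* if $\varphi_-=-\varphi_+=2a$ with $a=u/\sqrt N$. Then $\kappa=-\tanh a=-a+O(a^3)$. Under $m$, given $h(x)$, the two sides of $h$ are independent walks with outward drift $\tanh a$. For fixed $u>0$, and $k$ of the parity of $x$,
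$$m(h(x)=k)\asymp N^{-1/2}e^{2ak},\qquad m(\min h\le k)\le Ce^{2ak}. \tag{3.4}$$

**Lemma 3.2.** *Under (2.1), for every initial state, $T\le1$ and $q\ge1$, the variable $(\min X_0-\min X_T)_+$ has $L^q$ norm at most $C_q$.*

*Proof.* By Lemma 3.1(a), it suffices to bound from below the process with $1$-reservoirs started from $m(\,\cdot\,|\max h\le0)$. By (3.1), its law at time $t$ is at most $Ce^{\kappa t}m$. By (3.4), $P(\min\tilde h_t\le-k)\le Ce^{-2ak}$ for $t\le N^{3/2}$. ∎

### 3.3. The TASEP

In the TASEP, a ring at $x$ replaces $h(x)$ by $1+\min h(x\pm1)$, a missing neighbor being omitted. The clocks have rate $1$ in the bulk, and rates $\rho_-$ and $1-\rho_+$ at the ends. This rule preserves the order of heights exactly.

For the TASEP we also allow $(\rho_-,\rho_+)=(1,0)$, and we call this process the *free* TASEP. Then:
$$\text{the free TASEP on }I\text{ dominates the restriction to }I\text{ of any TASEP with the same data on }I. \tag{3.5}$$
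Updating either $h$ or $g$ at $x$ turns $\min(h+g)$ into $\min_{z\ne x}(h+g)(z)$. Hence
$$\min(h_t+g)=\min(h+g_t), \tag{3.6}$$
where $g_t$ is the TASEP which uses the same clocks in reversed order.

We use the following known results. Put $\mathfrak X=(B-\mathbf e)/\sqrt2$. Its law has full support among continuous functions vanishing at $0$.

**(T1)** The stationary profile $X_0-X_0(0)$ of the free TASEP converges to $\mathfrak X$ in $C[0,1]$ [DEL]. With $u$-reservoirs it converges to $(B-B^u)/\sqrt2$, where $B^u$ is an independent Brownian motion tilted by $\exp\{-\sqrt2u(B^u(1)-2\min B^u)\}$ [BWW, BZ]. By Pitman's theorem, $B^u\Rightarrow\mathbf e$ as $u\to\infty$.

**(T2)** If $\rho_-=1-\rho_+=\alpha$, then $J_N=Z_{N-1}/Z_N$, where [DEHP]
$$Z_N=\sum_{k=1}^N b_{N,k}(k+1)\alpha^{-k},\qquad b_{N,k}=\frac{k(2N-1-k)!}{N!\,(N-k)!}.$$
For the free TASEP this gives $J_N=(N+2)/(4N+2)$, so that $j_N\to3/4$.

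The limit is the same with $u_N$-reservoirs if $u_N\to\infty$. Indeed, $2^kb_{N,k}/k$ decreases in $k$, so the weights defining $Z_N$ give $k^2$ a mean $O(N/u_N^2)$. Moreover, $b_{N-1,k}/b_{N,k}=1/4+3/(8N)+O(k^2/N^2)$.

**(T3)** For every $\epsilon>0$, the $\epsilon$-mixing time of the free TASEP is $O(N^{3/2})$ [S, SS].

**(T4)** The TASEP $\Gamma_s$ on $\mathbb Z$ started from $|z|$ satisfies, for $s\ge1$ and $|z|\le3s/4$ [J, LR],
$$P\big(|\Gamma_s(z)-(s^2+z^2)/2s|>\lambda s^{1/3}\big)\le Ce^{-c\lambda}.$$

**(T5)** For the TASEP on $\mathbb Z$ started from $\nu_\rho$, the variable $\xi=h_t(\lfloor(1-2\rho)t\rfloor)-h_0(0)$ satisfies
$$P(|\xi-E\xi|>\lambda t^{1/3})\le Ce^{-c\lambda}\qquad(t\ge1), \tag{3.7}$$
uniformly for $\rho$ in compact subsets of $(0,1)$ [BFP, EJS, LS].

### 3.4. Two comparisons with the TASEP

**Lemma 3.3.** *The bound (3.7) holds for the process with kernel $p$ on $\mathbb Z$.*

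The proof is in Appendix B. We say that two tight sequences of random vectors *merge* if their limit laws coincide along every subsequence on which both converge.

**Proposition 3.4.** *If $u_N\to\infty$ slowly enough, the following holds. Let $Y$ and $Z$ be the rescaled height processes of $L$ and of $L_0$, with $u_N$-reservoirs, started from profiles converging uniformly to $f\in C[0,1]$. For rational $T>0$ and $g_1,\dots,g_k\in C[0,1]$, the vectors $(\min(Y_T+g_j))_j$ and $(\min(Z_T+g_j))_j$ merge.*

The proof is in Section 5. It uses Section 4.1, which does not depend on it.

## 4. Proofs

A probability is called *negligible* if it decays faster than every power of the length scale under consideration.

### 4.1. Proof of Proposition 2.1

Fix $c_0>0$ such that $|1-2\rho_\pm|\le1-4c_0$. Let $I\subset[0,N]$ be an interval of length $n\ge1$, and let $y\in I$. Denote by $\mathcal S$ the event
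$$|h_t(x)-h_t(x')|\le(1-3c_0)|x-x'|+n^{1/10}\qquad(x,x'\in I,\ t\le n^{3/2}).$$
Suppose that the initial law is at most a constant times a measure lying between $\nu_{\rho_+}$ and $\nu_{\rho_-}$. Then $P(\mathcal S^c)$ is negligible. This follows from attractiveness at integer times and from a Poisson bound between them.

The next lemma says that one low point holds down the whole interval at a later time, whatever the reservoirs do.

**Lemma 4.1.** *Let $I_t=y+(t/n^{3/2})^{4/7}(I-y)$ and*
$$\Xi=n^{-1/2}\sup\{\tilde h_t(x)-h_0(y):\ t\le n^{3/2},\ x\in I_t\}.$$
*For every initial state and every $q\ge1$, we have $E[\Xi^q;\mathcal S]\le C_q$.*

*Proof.* We may assume that $n$ is large. Measure space, time and height in the units $n$, $n^{3/2}$ and $\sqrt n$. Normalize so that $I=[0,1]$ and $h_0(y)=0$. Write $I_t=[l,r]$, whose length is $s=t^{4/7}$, and define
$$\phi(t,x)=1+\lambda\big[4s^{1/4}-(x-l)^{1/4}-(r-x)^{1/4}\big].$$
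We have $1\le\phi\le1+4\lambda$. Let $\lambda_0$ be a large constant and $\lambda_0\le\lambda\le n^{1/100}$. We show that the probability that $\mathcal S$ holds and $\tilde h$ exceeds $\phi$ is at most $C_q\lambda^{-q}$, for every $q$. This suffices, because Poisson bounds give $\|\Xi\|_q\le C_qn$.

*Step 1: properties of $\phi$.* Let $d=\min(x-l,r-x)$. Since $\dot s=\frac47s^{-3/4}$,
$$|\partial_x^i\partial_t^j\phi|\le C\lambda d^{1/4-i-7j/4}\qquad(1\le i+j\le2). \tag{4.1}$$
If $d\ge s/4$, then $\phi_t\ge c\lambda d^{-3/2}$. If $d\le s/4$, then $\phi_x^2\ge c\lambda^2d^{-3/2}$. In both cases,
$$\sigma:=\phi_t+\tfrac12\phi_x^2\ge c(\lambda d^{-3/2}+\phi_x^2). \tag{4.2}$$
Thus $\phi$ is a strict supersolution of the macroscopic equation for $\tilde h$.

*Step 2: the first contact.* Let $t^*$ be the infimum of the times at which $\tilde h$ exceeds $\phi$. Let $x^*$ maximize $\tilde h-\phi$ at that time. Up to a negligible probability $t^*\ge n^{-5/4}$, because before that time the heights involved are $O(n^{2/7})$ in lattice units.

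In the region where $t\ge n^{-5/4}$ and $|\phi_x|\le\sqrt n$, we have $d\ge cn^{-5/7}$. There the slope of $\phi$, in lattice units, changes by at most $C\lambda n^{-1/4}$ per site. It follows that, on $\mathcal S$,
$$|\phi_x(t^*,x^*)|\le(1-c_0)\sqrt n .$$
Otherwise, since $\phi$ is convex in $x$, moving $n^{1/5}$ sites towards the center of $I_t$ would increase $\tilde h-\phi$.

*Step 3: local barriers.* Consider a point $(t_0,x_0)$ with $t_0\ge n^{-5/4}$ and $|\phi_x|\le(1-c_0)\sqrt n$. With all quantities evaluated at this point, put
$$\Lambda=\lambda d^{-1/4},\qquad b=d\Lambda^{-3/4},\qquad \epsilon=\phi_x,\qquad \tau=10\sqrt b/\sigma .$$
By (4.2),
$$nb\ge n^{1/8},\qquad \tau\le Cd^{7/4}\Lambda^{-11/8},\qquad \tau^{1/3}+|\epsilon\tau|^{1/2}\le C\Lambda^{-1/16}\sqrt b . \tag{4.3}$$
Consider the box $|x-x_0|\le b$, $t_0-2\tau\le t\le t_0+\tau$. By (4.1), $\phi$ differs there from its tangent plane by $O(\Lambda^{-1/8}\sqrt b)$.

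At time $t_0-2\tau$, start a process $U$ on $\mathbb Z$ from the Bernoulli measure of mean slope $\epsilon$. Let $D(t,x)$ be the centered increment of $U(x)$ since that time. By stationarity and Lemma 3.3, the increments of $D$ have $L^q$ norms at most
$$C_q\big(|\Delta t|^{1/3}+|\epsilon\Delta t|^{1/2}+|\Delta x|^{1/2}+n^{-1/2}\big).$$
Also $D$ vanishes initially. Apply Kolmogorov's chaining argument in strips of width $\Lambda^{-1/8}b$, with a Poisson bound below the lattice scale. By (4.3), for every $q$,
$$P\big(\sup\nolimits_{\rm box}|D|>\sqrt b\big)\le C_q\Lambda^{-q}. \tag{4.4}$$

Now subtract from all heights the affine function with spatial slope $\epsilon$ and time derivative $-\epsilon^2/2$ which agrees with the tangent plane at the bottom of the box. Measure the result in units of $\sqrt b$. The tangent plane becomes a function of time alone, which increases linearly from $0$ to $30$.

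Start $U$ with value $4$ at $x_0$, and condition its initial profile to lie within $1$ of $4+30|x-x_0|/b$. This event has probability bounded below, so (4.4) remains true. Outside the event in (4.4), $U$ stays within $2$ of this function.

Suppose that $|t^*-t_0|\le\tau$ and $|x^*-x_0|\le b/30$. Up to time $t^*$ we then have:

- at the bottom of the box, $\tilde h\le1$ and $\tilde U\ge3$;
- on its sides, $\tilde h\le31$ and $\tilde U\ge32$;
- at $(t^*,x^*)$, $\tilde h\ge9$ and $\tilde U\le7$.

By Lemma 3.1(b) and (4.3), this has negligible probability.

*Step 4: union bound.* The possible contact points with $d\asymp2^{-k}$ are covered by at most $(\lambda2^k)^C$ such neighborhoods. Only $O(\log n)$ values of $k$ occur. Summing (4.4) over these neighborhoods, with $q$ large, concludes the proof. ∎

Apply the lemma to the stationary process, with $y$ a minimizer of $h_0$ on $I$. This gives
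$$\max_I\tilde h_{n^{3/2}}\le\min_Ih_0+\sqrt n\,\Xi. \tag{4.5}$$
Since $j_N\ge0$, the left side has mean at least $E\max_Ih_0$. Hence $E[\max_Ih_0-\min_Ih_0]\le C\sqrt n$, which is Proposition 2.1. ∎

We record two consequences. For $1/\delta\in\mathbb N$, let $f^+$ and $f^-$ be the piecewise linear functions whose values at $j\delta$ are the maximum and the minimum of $f$ on $[(j-1)\delta,(j+1)\delta]\cap[0,1]$. Then $f^-\le f\le f^+$.

**Lemma 4.2.** *Assume (2.1).*

*(i) For every initial state, $(\|X_T\|_\infty-\|X_0\|_\infty)_+$ has bounded moments of all orders, locally uniformly in $T$. In the stationary state, so does $\|X_T-\min X_0\|_\infty$.*

*(ii) Let $\Psi$ be an increasing functional with $\Psi(f+c)=\Psi(f)+c$. In the stationary state,*
$$E[\Psi(X_0^+)-\Psi(X_0^-)]\le C\delta^{1/4}.$$

*Proof.* (i) In the stationary state and for $T\le1$, (4.5) gives $\max X_T\le\min X_{T-1}+\Xi$. Lemma 3.2 bounds $\min X_{T-1}-\min X_0$ and $\min X_0-\min X_T$ from above. Iteration gives larger $T$, and Lemma 3.1(a) gives other initial states.

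(ii) Apply (4.5) to $O(1/\delta)$ intervals of length $2\delta N$. At time $T=(2\delta)^{3/2}$ we get $X_T^+\le X_0^-+\sqrt{2\delta}\max_j\Xi_j$. Fourth moments give $E\max_j\Xi_j\le C\delta^{-1/4}$. Finally, $E\Psi(X_T^+)\ge E\Psi(X_0^+)$ because $j_N\ge0$. ∎

### 4.2. Proof of Theorem 2.2

Choose $u_N\to\infty$ so slowly that the following hold:

- Proposition 3.4 applies;
- the stationary TASEP with $u_N$-reservoirs converges to $\mathfrak X$;
- $\varphi_-$ and $-\varphi_+$ are at least $2u_N/\sqrt N$.

Let $Y$ and $Z$ be as in Proposition 3.4, and let $Z^*$ be the free TASEP with the same initial profile. Statements proved for convergent sequences of initial profiles hold uniformly on compact subsets of $C[0,1]$. Define
$$\psi(f)=E[\min(f+\mathfrak X)-\min\mathfrak X].$$

*Step 1: the process $Z$.* We claim that $Z_T$ is tight in $C[0,1]$, and that
$$\|Z_T^*-Z_T\|_\infty\to0\ \text{in probability},\qquad E\psi(Z_T)\to\psi(f)+\tfrac34T. \tag{4.6}$$

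Define $\psi_N$ and $\psi_N^*$ as $\psi$, using the stationary profiles of $Z$ and $Z^*$ in place of $\mathfrak X$. By (T1), both differ from $\psi(f)$ by $o(1)(1+\|f\|_\infty)$. By (3.6) and (T2), both $E\psi_N(Z_T)$ and $E\psi_N^*(Z_T^*)$ converge to $\psi(f)+3T/4$. Lemma 4.2(i), applied to $Z$, gives the second claim in (4.6). It also gives
$$E[\psi_N^*(Z_T^*)-\psi_N^*(Z_T)]\to0. \tag{4.7}$$

Next, $Z_T^*-Z_T^*(0)$ is tight. Indeed, by contraction, $Z^*$ stays within $\epsilon$ of a stationary free TASEP conditioned to start within $\epsilon$ of $f$. The conditioning event has probability bounded below, so the profile of this process at time $T$ is tight modulo constants.

We have $Z_T\le Z_T^*$. Suppose that the gap exceeds $\epsilon$ at some point. Then $\min(Z^*_T+g)-\min(Z_T+g)\ge\epsilon/2$ for every $g$ within $\epsilon/4$ of $Z_T^*(0)-Z_T^*$. By tightness, full support and (4.7), the probability of such a gap tends to $0$. This proves the claim.

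Proposition 3.4 now extends to minima over nondegenerate closed intervals $A$. To see this, let $A'\subset A$ be a slightly smaller interval. For $K$ large in terms of $\|F\|_\infty$,
$$\min(F+K\operatorname{dist}(\cdot,A))\le\min_AF\le\min(F+K\operatorname{dist}(\cdot,A')). \tag{4.8}$$
For tight continuous $F$, the two bounds are close when $A'$ is close to $A$ and $K$ is large. Using the uniform integrability in Lemma 4.2(i), we also obtain
$$E\psi(Y_T)\to\psi(f)+\tfrac34T. \tag{4.9}$$

*Step 2: $\limsup j_N\le3/4$.* Let $X$ be the stationary process, normalized by $\min X_0=0$. Fix a small $w>0$ and a rational $\tau$ much smaller than $w$, and put $H=\tau^{-1/10}$.

Let $\Theta$ be the largest of $\|X_0\|_\infty$, $\|X_\tau\|_\infty$ and the values $X_t(w)$, $X_t(1-w)$ for $t\le\tau$. It has bounded moments. This follows from Lemma 4.1, applied from time $\tau-1$, and from Lemmas 3.2 and 4.2(i). In particular, $P(\Theta>H)\le C\tau^{10}$.

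Let $\chi:[0,1]\to[0,1]$ be continuous, equal to $1$ outside $[2w,1-2w]$, and equal to $0$ on $A=[3w,1-3w]$. Start $Y$, with the same clocks as $X$, from a lattice approximation from above of
$$f=\min(X_0^+,H)+4H\chi .$$
For fixed $\delta$ and $\tau$, this function ranges over a compact set.

We claim that $Y$ stays above $H$ at $w$ and $1-w$ until time $\tau$, except with probability $C\tau^{10}+o(1)$. By symmetry we consider $w$.

Apply Lemma 4.1 from the first time at which $Y(w)\le H$, choosing $n$ so that the final time is $2\tau$. The strong Markov property bounds the probability of such a drop by
$$2P(Y_{2\tau}(w)\le3H/2)+o(1).$$
Here, to ensure the event $\mathcal S$, we apply Lemma 4.1 to a copy started from $\nu_{1/2}$ conditioned to lie within $1/2$ of $f$. By Lemma 3.1(a), this copy stays within $1$ of $Y$.

By Step 1, the last display is at most $2P(Z^*_{2\tau}(w)\le2H)+o(1)$. By (3.5), $Z^*$ dominates a TASEP on $\mathbb Z$ started from $\nu_{1/2}$, with height $3H$ at $w$, and conditioned to start below $f$ on $[0,1]$. The conditioning event has probability at least $e^{-C_wH^2}$. Hence (T5) bounds the last probability by $C\exp\{C_wH^2-cH\tau^{-1/3}\}$, which proves the claim.

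By Lemma 3.1(b), we conclude that $X_\tau\le Y_\tau+o(1)$ on $A$, outside an event of probability $C\tau^{10}+o(1)$.

Define $\psi_A$ as $\psi$, but on the interval $A$, using the limiting stationary profile of the free TASEP on $A$. By (3.5), (3.6) and (T2) on this interval, and by Step 1,
$$E[\psi_A(Y_\tau)\,|\,X_0]\le\psi_A(X_0^+)+\frac{3\tau}{4(1-6w)}+o(1).$$
On the exceptional event we use the Cauchy–Schwarz inequality, the moments of $\Theta$, and Lemma 3.2 for $Y$. Together with Lemma 4.2(ii), this gives
$$\tau j_N=E[\psi_A(X_\tau)-\psi_A(X_0)]\le\frac{3\tau}{4(1-6w)}+C\delta^{1/4}+C\tau^2+o(1).$$
Divide by $\tau$. Then let $N\to\infty$, $\delta\to0$, $\tau\to0$ and $w\to0$, in this order.

*Step 3: the current.* Now start $Y$ from a lattice approximation of $X_0^-$. For fixed $\delta$, these profiles are tight in $C[0,1]$. By Lemma 3.1(a), $Y_T\le X_T+o(1)$, the error being uniform in space and small in $L^1$. By (4.9),
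$$E[\psi(X_T)-\psi(Y_T)]=E[\psi(X_0)-\psi(X_0^-)]+T(j_N-\tfrac34)+o(1). \tag{4.10}$$
The left side is at least $-o(1)$. The first term on the right is at most $C\delta^{1/4}$. Hence $\liminf j_N\ge3/4$. With Step 2, this proves the formula for $J_N$.

*Step 4: the fluctuations.* We now know that (4.10) is at most $C\delta^{1/4}+o(1)$. The difference $\min(X_T+g)-\min(Y_T+g)$ is asymptotically nonnegative and is Lipschitz in $g$. Since $\mathfrak X$ has full support, for every continuous $g$,
$$\lim_{\delta\to0}\limsup_NE\big|\min(X_T+g)-\min(Y_T+g)\big|=0 .$$

Put $M(f)=(\min(f+g_j)-\min f)_{j\le k}$. The vector $M(X_T)$ has the law of $M(X_0)$, and it is close to $M(Y_T)$. The latter merges with $M(Z_T^*)$. By (T3) and (T1), the limit laws of $M(Z_T^*)$ are close to the law of $M(\mathfrak X)$ when $T$ is large, uniformly in $\delta$. Letting $N\to\infty$, $\delta\to0$ and $T\to\infty$, we obtain $M(X_0)\Rightarrow M(\mathfrak X)$.

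By (4.8), it follows that $X_0^-\Rightarrow\mathfrak X^--\min\mathfrak X$ for each $\delta$.

It remains to exclude upward spikes. Divide $[0,1]$ into $k$ equal intervals $A$. Then
$$\|X_0-X_0^-\|_\infty\le\sum_A\big(\max_AX_0^+-\max_AX_0^-\big)+\max_A\operatorname{osc}_AX_0^- .$$
The sum has mean at most $Ck\delta^{1/4}$, by Lemma 4.2(ii). The last term vanishes in probability as $N\to\infty$, $\delta\to0$ and $k\to\infty$. Therefore $X_0-X_0(0)\Rightarrow\mathfrak X$.

The process in the theorem is $-(X_0-X_0(0))/2$. The moment bounds follow from Lemma 4.2(i). Finally, $E\mathbf e(x)=2\sqrt{2x(1-x)/\pi}$. ∎

### 4.3. Proof of Theorem 2.3

We first show that adding a particle multiplies $\mu_N(\eta)$ by a factor in $[e^{\varphi_+},e^{\varphi_-}]$. The adjoint of $L$ in $L^2(\nu_{\rho_-})$ is an attractive generator plus the potential
$$(\rho_--\rho_+)\sum_{x\le N<y}\Big[\frac{p(y-x)}{1-\rho_-}+\frac{p(x-y)}{\rho_-}\Big](\rho_--\eta_x).$$
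This potential is decreasing in $\eta$. By the Feynman–Kac formula, the density of $\nu_{\rho_-}e^{tL}$ with respect to $\nu_{\rho_-}$ is decreasing. So is its limit $d\mu_N/d\nu_{\rho_-}$. Symmetrically, $d\mu_N/d\nu_{\rho_+}$ is increasing.

Thus, for $F=2^N\mu_N$, the function $\log F$ is $C$-Lipschitz for the Hamming distance. Let $\mu'$ be the stationary state with $u_N$-reservoirs, where $u_N$ is as above and $u_N\le N^{1/5}$. The same bound applied to $\mu'$, and the chain rule for relative entropy, give $H(\mu'|\nu_{1/2})\le Cu_N^2$.

The stationary state with the left reservoir of $\mu_N$ and the right reservoir of $\mu'$ dominates both measures. By Theorem 2.2, all three have $N/2+o(\sqrt N)$ particles on average. Hence $\mu_N$ and $\mu'$ can be coupled at mean Hamming distance $o(\sqrt N)$. By the entropy inequality,
$$E_{\mu_N}\log F\le E_{\mu'}\log F+o(\sqrt N)\le H(\mu'|\nu_{1/2})+o(\sqrt N)=o(\sqrt N).$$
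Since $E_{\mu_N}(\log F)_-\le1$, the theorem follows. ∎

## 5. A comparison statement

In this section we prove Proposition 3.4. The system has $u$-reservoirs with $u>0$ fixed, and constants may depend on $u$.

By Duhamel's formula and (3.3), we must control the pairing of two gradients. One belongs to a density evolved by $L^*$, and the other to a test function evolved by $L_0$. Both have norms of order one. We show that they live on disjoint sets: the second is carried by points near which $h$ looks like a valley, and the first vanishes on such points.

### 5.1. Valleys

Fix a small $\gamma>0$, specified in Appendix D. Let $S$ be a two-sided simple random walk with $S(0)=0$. For $r\in[1,2]$, we say that $(x,h)$ is an *$(\ell,r)$-valley* if $\min(x,N-x)\ge r\ell^2$ and the path $\omega(z)=h(x+z)-h(x)$ satisfies
$$\omega(z)\ge-\ell^\gamma(|z|^{1/2}+2-r)\qquad\text{for }|z|\le\ell^2, \tag{5.1}$$
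$$P\big(S(z)\ge\omega(z)-r\ell^\gamma\text{ for all }|z|\le\ell\big)\le\ell^{-2-15\gamma}. \tag{5.2}$$
These conditions are increasing in $\omega$, and they become stronger as $r$ increases. The parameter $r$ provides room for small perturbations of $h$.

Let $\mathcal V(\ell_0,\ell_1,r)$ be the set of triples $(t,x,h)$ such that $t\ge r\ell_1^2$ and $(x,h)$ is an $(\ell,r)$-valley for every dyadic $\ell\in[\ell_0,\ell_1]$.

For $\theta\in\mathbb C$, put $Q_t^\theta=\exp\{t(L_0^*+\theta V^*-\kappa/2)\}$. For $\theta\in[0,1]$, (3.1) shows that $Q_t^\theta$ is $e^{\kappa t/2}$ times a Markov semigroup, whose generator we denote by $\hat L_\theta$.

**Lemma 5.1.** *Let $s_\ell=\ell^{3/2+6\gamma}$. For $s\in[s_\ell,s_\ell+1]$ and every $f$,*
$$\big\|\mathbf 1_{(\ell,1)\text{-valleys}}\,\nabla Q_s^0f\big\|^2\le C\ell^{-\gamma}\|\nabla f\|^2 .$$

For the next lemma, let $h$, $g$ and $g'$ be independent two-sided walks issued from $0$ at the site $x$, each with outward drift $\tanh a$. Let $\mathbb Q$ be their law conditioned on $h+g\ge0$ and $h+g'\ge0$ on $[0,N]$, and on $h(x\pm1)=-1$.

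**Lemma 5.2.** *For each large $\ell$, all sufficiently large $N$, and $\min(x,N-x)\ge2\ell^2$,*
$$\mathbb Q\big((x,h)\text{ is not an }(\ell,2)\text{-valley}\big)\le C\ell^{-\gamma}.$$
*Moreover, for the unconditioned walks, the probability that $h+g\ge0$ and $h+g'\ge0$ on the longer side of $x$ is at most $CN^{-2/3}$.*

These lemmas are proved in Appendices C and D.

### 5.2. Densities have no gradient on valleys

Consider sequences $\mathbf f=(f_N(t,h))_N$, with $t\ge0$, modulo functions of $(N,t)$ alone. Let $\mathcal B$ be the completion of the space of such sequences for the norm
$$\|\mathbf f\|_{\mathcal B}^2=\sup_N\int_0^\infty\|\nabla f_N(t)\|^2dt .$$
Let $\|\nabla f\|_{\mathcal V}$ be the same space-time norm restricted to a set $\mathcal V$. Define the seminorms
$$[\mathbf f]_{\ell_0,r}=\lim_{\ell_1\to\infty}\limsup_{N\to\infty}\|\nabla f_N\|_{\mathcal V(\ell_0,\ell_1,r)}.$$
They increase with $\ell_0$. Let $\mathcal B_0$ be the closed subspace on which they vanish for all $\ell_0$ and all $r\in(1,2]$.

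**Proposition 5.3.** *If $\sup_N\|F_N\|<\infty$, then $(Q_t^1F_N)_N\in\mathcal B_0$.*

*Proof.* By (3.2) and (3.3), the operators $L_0^*+\theta V^*$ satisfy (3.2) for $\theta$ in a complex neighborhood of $[0,1]$ which does not depend on $N$. The energy estimate shows that $\mathbf f^\theta=(Q_t^\theta F_N)_N$ is bounded in $\mathcal B$ on this neighborhood. By Cauchy's estimates, it is an analytic $\mathcal B$-valued function.

For $\theta\in[0,1]$ and fixed $s$, define
$$(\mathcal T_s^\theta f)(t)=\int_s^{s+1}Q_v^\theta f(t-v)\,dv,$$
with the convention that $f$ vanishes at negative times. We need three facts.

*(a) $\mathcal T_s^\theta$ is bounded on $\mathcal B$ and preserves $\mathcal B_0$.*

The commutator of $\nabla_x$ with $\hat L_\theta$ involves only moves near $x$, and it annihilates constants. It is therefore bounded by $\mathcal K|\nabla f|$. Duhamel's formula gives the pointwise bound
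$$|\nabla Q_v^\theta f|\le e^{Cv}e^{v(\hat L_\theta+\mathcal K)}|\nabla f| .$$
The kernel on the right has row sums and $m$-column sums at most $C_s$. It is also at most $C_s$ times the transition kernel of a Markov chain on pairs $(x,h)$. In this chain, $x$ and each height make bounded jumps at bounded rates.

With probability $1-O_s(1/\ell)$, neither $x$ nor any height within distance $2\ell^2$ of $x$ moves by more than $\ell^{\gamma/2}$. On this event an $(\ell,r)$-valley becomes an $(\ell,r')$-valley, for fixed $1<r'<r$ and large $\ell$. Sum these probabilities over dyadic $\ell\ge\ell_0$ and apply Schur's test. For large $\ell_0$ we get
$$[\mathcal T_s^\theta\mathbf f]_{\ell_0,r}\le C_s[\mathbf f]_{\ell_0,r'}+C_s\ell_0^{-1/2}\|\mathbf f\|_{\mathcal B}.$$
Since the left side increases with $\ell_0$, (a) follows.

*(b) $\|\mathcal T_s^\theta-\mathcal T_s^0\|\le C_s\theta$.*

The function $(Q_v^\theta-Q_v^0)f$ solves the equation of $Q^\theta$, with zero initial value and source $\theta V^*Q_v^0f$. By (3.2), (3.3) and the pointwise bound in (a),
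$$\int_0^{s+1}\|\nabla(Q_v^\theta-Q_v^0)f\|^2dv\le C\theta^2\int_0^{s+1}\|\nabla Q_v^0f\|^2dv\le C_s\theta^2\|\nabla f\|^2 .$$

*(c) If $\mathbf f-\mathcal T_s^0\mathbf f\in\mathcal B_0$ for every $s$, then $\mathbf f\in\mathcal B_0$.*

For every dyadic $\ell\ge\ell_0$, Lemma 5.1 gives
$$[\mathbf f]_{\ell_0,r}=[\mathcal T^0_{s_\ell}\mathbf f]_{\ell_0,r}\le C\ell^{-\gamma/2}\|\mathbf f\|_{\mathcal B}.$$
Let $\ell\to\infty$.

Now expand $\mathbf f^\theta=\sum_k\theta^k\mathbf f_k$. The difference $\mathbf f^\theta-\mathcal T_s^\theta\mathbf f^\theta$ vanishes for $t>s+1$, so it belongs to $\mathcal B_0$. Suppose that $\mathbf f_j\in\mathcal B_0$ for all $j<k$. By (a), for small real $\theta>0$,
$$(1-\mathcal T_s^\theta)\,\theta^{-k}\Big(\mathbf f^\theta-\sum_{j<k}\theta^j\mathbf f_j\Big)\in\mathcal B_0 .$$
Letting $\theta\to0$ and using (b), we get $(1-\mathcal T_s^0)\mathbf f_k\in\mathcal B_0$. By (c), $\mathbf f_k\in\mathcal B_0$.

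Thus all Taylor coefficients of $\theta\mapsto\mathbf f^\theta$ vanish in the quotient $\mathcal B/\mathcal B_0$. By analytic continuation, $\mathbf f^1\in\mathcal B_0$. ∎

### 5.3. Test functions have their gradient on valleys

Let $g$ be a random height function with law $m(\,\cdot\,|\,g(y)\le k_0)$, where $k_0=O(\sqrt N)$. Put
$$\Phi(h)=P(h+g\ge0),\qquad \Phi_t=e^{-\kappa t/2}e^{tL_0}(\Phi-1).$$
By (3.4), $1-\Phi(h)\le C\min(1,e^{-2a\min h})$, and hence $\|1-\Phi\|\le C$. By (3.2),
$$\int_0^\infty\|\nabla\Phi_t\|^2dt\le C. \tag{5.3}$$

**Lemma 5.4.** *Fix $T$ and let $\mathsf T=TN^{3/2}$. For large $\ell_0$ and every $\ell_1\ge\ell_0$,*
$$\limsup_N\int_0^{\mathsf T}\big\|\mathbf 1_{\mathcal V(\ell_0,\ell_1,2)^c}(t)\,\nabla\Phi_{\mathsf T-t}\big\|_+^2\,dt\le C\ell_0^{-\gamma},$$
*where $\|\cdot\|_+$ counts only the pairs $(x,h)$ with a local maximum at $x$.*

*Proof.* Let $h$ have a local maximum at $x$, with $h(x)=k$. By (3.6),
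$$|\nabla_xe^{tL_0}\Phi(h)|=P\big(h+g_t\ge0,\ g_t(x)=-k\big). \tag{5.4}$$
By (3.1), $g_t$ has law $G_tm$, where $G_t\le Ce^{\kappa t}$. The function $G_t$ is decreasing in the height, because the reversed TASEP preserves order.

Fix $t$, $x$ and $k$. Then $m(h)$ times the square of (5.4) is the $h$-marginal of a measure on triples $(h,-g,-g')$. Up to normalization and a shift of heights, this measure is $\mathbb Q$ weighted by $G_t(g)G_t(g')$.

The admissible triples form a distributive lattice, on which $\mathbb Q$ is log-modular. The weight is increasing in $(h,-g,-g')$. By the FKG inequality, it can only decrease the probability of not being a valley. Lemma 5.2 and (5.3) thus give the desired bound, except for a bounded set of times and a bounded set of sites near the ends.

To treat these, suppose that $x\le N/2$, the other case being symmetric. Let $\pi(h)$ be the probability that a walk $g$ with drift $\tanh a$, issued from $-k$ at $x$, satisfies $h+g\ge0$ on $[x,N]$. This quantity depends only on the increments of $h$. We bound (5.4) in two ways.

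First, $G_t\le Ce^{\kappa t}$ and (3.4) give the bound $CN^{-1/2}e^{\kappa t-2ak}\pi(h)$.

Second, the initial height $g(y)$ has a geometric law and is independent of the increments. Hence $g_t(x)$, given the increments of $g_t$, has atoms at most $CN^{-1/2}$. Also, the particle configuration of $g_t$ dominates $\nu_{\rho_+}$. This gives the bound $CN^{-1/2}\pi(h)$.

With $W_k=e^{2ak-\kappa t}$, the second part of Lemma 5.2 yields
$$\|\nabla_x\Phi_t\|^2\le CN^{-3/2}\sum_kW_k\min(1,W_k^{-2})\,E[\pi(h)^2]\le CN^{-5/3}.$$
A bounded set of sites therefore contributes $O(N^{-1/6})$, and a bounded set of times contributes $O(N^{-2/3})$. ∎

### 5.4. Proof of Proposition 3.4

Fix $f,g\in C[0,1]$, $\epsilon>0$, $T>0$ and an integer $u$. For $0\le i\le u^2$, let $g^i$ be independent height functions as in Section 5.3, with $y_i=\lfloor iN/u^2\rfloor$ and $k_i=\sqrt N\,g(y_i/N)$. Let $\Phi^i$ be the corresponding test functions, and put
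$$\Phi(h)=P\big(h+\min_ig^i\ge0\big).$$
In (3.6), all the $g^i$ evolve with the same clocks. Therefore $|\nabla e^{tL_0}\Phi|\le\sum_i|\nabla e^{tL_0}\Phi^i|$, and (5.3) and Lemma 5.4 hold for $\Phi$ as well.

Start both processes from $m$ conditioned on the event that $N^{-1/2}(h+\mathsf T/2)(\,\cdot\,N)$ lies within $\epsilon$ of $f$. The shift by $\mathsf T/2$ centers the heights at the final time. Let $F'$ be the density of this law with respect to $m$, and put $F=e^{\kappa\mathsf T/2}F'$.

By Donsker's theorem, the conditioning event has measure at least $ce^{-a\mathsf T}$. Since $(\kappa+a)\mathsf T=O(1)$, we get $\|F\|\le C$. Duhamel's formula and (3.3) give
$$\big|\langle F',(e^{\mathsf TL}-e^{\mathsf TL_0})\Phi\rangle\big|\le\int_0^{\mathsf T}\big\langle|\nabla Q_t^1F|,\ \mathcal K|\nabla\Phi_{\mathsf T-t}|\big\rangle\,dt .$$

Split the right side according to whether $(t,x,h)\in\mathcal V(\ell_0,\ell_1,3/2)$. The first part vanishes as $N\to\infty$ and then $\ell_1\to\infty$, by Proposition 5.3 and (5.3). In the second part, for large $\ell_0$, the neighbors of $(x,h)$ and their flips lie outside $\mathcal V(\ell_0,\ell_1,2)$. By Lemma 5.4 and the energy bound for $Q_t^1F$, this part is asymptotically $O(\ell_0^{-\gamma/2})$. Since $\ell_0$ is arbitrary,
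$$\langle F',(e^{\mathsf TL}-e^{\mathsf TL_0})\Phi\rangle\to0 . \tag{5.5}$$

After rescaling, $g^i$ converges as $N\to\infty$ to
$$g(i/u^2)-\mathcal E_i+u|x-i/u^2|+B^i(x-i/u^2),$$
where $\mathcal E_i$ is exponential with rate $2u$ and $B^i$ is a two-sided Brownian motion. A union bound over $i$ shows that the minimum of these functions converges to $g$, uniformly in probability, as $u\to\infty$.

A diagonal argument now gives (5.5), together with this last convergence, for all $u_N\to\infty$ growing slowly enough. It does so simultaneously for rational $T,\epsilon$ and for $f,g$ in a countable dense set. By Lemma 3.1(a), for all continuous $f,g$ and all $\epsilon>0$,
$$P(\min(Y_T+g)\ge0)\le P(\min(Z_T+g)\ge-\epsilon)+o(1),$$
and the same inequality holds with $Y$ and $Z$ interchanged.

Taking $g=\min_j(g_j-c_j)$, with real $c_j$, identifies the joint distribution functions of the two vectors. They are tight by Lemma 4.2(i), so they merge. ∎

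## Appendix A. Proof of Lemma 3.1

Write $I=[x_0,x_1]$ and $d=h-h'$. For a small $\lambda>0$, put
$$\Psi=e^{\lambda d(x_0)}+e^{\lambda d(x_1)}+\sum_{x_0<x\le x_1}\big|e^{\lambda d(x)}-e^{\lambda d(x-1)}\big|\ \ge\ \max_Ie^{\lambda d}.$$

A jump inside $I$ modifies $d$ in a window of bounded length. It fixes $d$ at the ends of the window and does not increase the total variation of $d$. If $d$ is monotone in the window, it remains so, and $\Psi$ is unchanged.

Otherwise, $\Psi$ increases by at most $C\lambda^2e^{\lambda d}$, where $d$ is evaluated in the window. In this case the window contains two opposite discrepancies at distance at most $R$. By (1.1), they annihilate at a rate bounded below, and this lowers $\Psi$ by at least $c\lambda e^{\lambda d}$. Each such pair is charged by a bounded number of clocks. For small $\lambda$, the annihilations therefore dominate.

In case (a), an exchange between the left reservoir and a site $x$ shifts $d$ on $[0,x-1]$ by $0$ or $\pm2$. Since $\rho_-\le\rho_-'$, a positive shift removes an upward step of $d$ at $x$. Hence $d(0)$ plus the total variation of $d$ does not increase. If $d$ is nondecreasing on $[0,x]$, then $\Psi$ is unchanged.

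Otherwise, $\Psi$ increases by at most $C\lambda^2e^{\lambda d}$, and $d$ has a downward step at some site $z\le x$. The reservoir removes this step at a rate bounded below, which lowers $\Psi$ by $c\lambda e^{\lambda d}$. The right end is treated in the same way. Thus $\Psi$ is a supermartingale.

In case (b), the moves near the endpoints add at most a constant to the drift before time $\sigma$. In both cases $\Psi_0\le Cn$, and the maximal inequality concludes the proof. ∎

## Appendix B. Proof of Lemma 3.3

By finite speed of propagation, we may work at the center $x$ of a very long interval with $\rho_\pm=\rho$. Then $\kappa=0$. Let $y=x+\lfloor(1-2\rho)t\rfloor$, and put $\bar\xi(h)=h(y)-E\xi$. The mean $E\xi$ is the same for $L$ and $L_0$.

Let $f_0$ be the indicator of $\{0\le h(x)<2\lceil t^{1/3}\rceil\}$, and normalize $m$ so that $f_0m$ is a probability measure. For $\beta=\pm ct^{-1/3}$ and a small $\alpha>0$, put
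$$f_s=e^{sL^*}f_0,\qquad \Phi_s=e^{(t-s)L_0}e^{\beta\bar\xi},\qquad W_s=\Phi_s^\alpha .$$
Since the TASEP is a contraction, $|\nabla\log\Phi_s|\le2|\beta|$. In particular, the values of $W$ at neighbors are comparable. Define
$$\mathcal A=\sum_{h,x}m\,W|\nabla_xf|^2,\qquad \mathcal D=\sum_h\ \sum_{x\text{ local minimum}}m\,Wf^2|\nabla_x\log\Phi|^2 .$$

The carré du champ identity for $L^*$ gives
$$\frac d{ds}\langle f^2,W\rangle\le-c\mathcal A+\langle f^2,(\partial_s+L_0)W\rangle+\langle f^2,VW\rangle .$$
By strict concavity of the power $\alpha$, the middle term is at most $-c\alpha\mathcal D$. By (3.3), the last term is at most $C\alpha(\mathcal A+\sqrt{\mathcal A\mathcal D})$. Here we use that the values of $f$ at neighbors differ by at most $\mathcal K|\nabla f|$.

The derivative is therefore nonpositive for small $\alpha$. By Jensen's inequality and (T5),
$$\langle f_t^2,e^{\alpha\beta\bar\xi}\rangle\le\langle f_0,\Phi_0\rangle^\alpha\le C .$$
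Moreover, $\sum_hm\,e^{-\alpha\beta\bar\xi/2}\mathbf 1\{\beta\bar\xi\ge0\}\le C$. The Cauchy–Schwarz inequality gives $\langle f_t,e^{\alpha\beta\bar\xi/4}\rangle\le C$ for both signs of $\beta$, which proves the lemma. ∎

## Appendix C. Proof of Lemma 5.1

Up to the factor $e^{\kappa s/2}$, $Q_s^0$ is the semigroup $\hat P_s$ of the reversed TASEP, in which local maxima flip down. As in (3.6),
$$h_s(y)=\max_z\,[h(z)-\Gamma^y(z)], \tag{C.1}$$
where $\Gamma^y$ is a TASEP at time $s$ started from $|z-y|$.

### C.1. Reduction to a moment of the discrepancy

Let $h$ have a local maximum at $x$. Evolve $h$ and $h^x$ with the same clocks, and put $\xi=h_s$. The update rule shows that the second process equals $\xi-2\cdot\mathbf 1_{I_x}$, where $I_x$ is an interval, possibly empty. By (C.1), $y\in I_x$ if and only if $x$ is the unique maximizer in (C.1). In particular, for fixed $h$ the intervals $I_x$ are disjoint.

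Write $I_x=[b,b']$, and divide it into the maximal intervals on which $\xi$ increases. Treat these runs from left to right, and lower each one site by site from its top. Every step flips a local maximum. When the site $z$ of the run $[c,c']$ is flipped, the configuration is
$$\xi_z=\xi-2\cdot\mathbf 1_{[b,c)\cup(z,c']}.$$
Put $w_z=[(1+z-b)(1+z-c)(1+c'-z)]^{1+\gamma}$, and let $\varrho$ be the number of sites of the longest run. By the Cauchy–Schwarz inequality,
$$|\nabla_x\hat P_sf(h)|^2\le M_x(h)\,E\sum_{z\in I_x}w_z^{-1}|\nabla_zf(\xi_z)|^2,\qquad M_x(h)=E\big[|I_x|^{2+\gamma}\varrho^{2+2\gamma}\big].$$

Sum over $x$, using disjointness, and integrate using $m\hat P_s=e^{-\kappa s}m$. For given $(b,c,c',z)$, the map $\xi\mapsto\xi_z$ is injective and changes $m$ by a bounded factor. Also, $w_z^{-1}$ is summable over $(b,c,c')$. Hence
$$\sum_{x,h}m(h)\,M_x(h)^{-1}|\nabla_xQ_s^0f(h)|^2\le C\|\nabla f\|^2,$$
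the terms with $M_x(h)=0$ being omitted. It remains to show that $M_x(h)\le C\ell^{-\gamma}$ whenever $(x,h)$ or $(x,h^x)$ is an $(\ell,1)$-valley.

### C.2. Domination by a random walk

Let $D=\ell^{1+5\gamma}$, rounded to an integer, and let $\Gamma=\Gamma_s$ be as in (T4). We claim that for $|x|\le D$ and every increasing event $\mathcal E$ of paths on $[-\ell,\ell]$,
$$P(\Gamma(x+\cdot)-\Gamma(x)\in\mathcal E)\le CP(S\in\mathcal E)+\text{negligible}. \tag{C.2}$$

Each state of $\Gamma$ has one more local minimum than local maxima. The forward equation therefore shows that $P(\Gamma=g)$ is $e^{-s}$ times the probability that the reversed TASEP started from $g$ has reached $|z|$ by time $s$. This probability is decreasing in $g$.

Condition on $\Gamma(x)$ and on $\Gamma$ outside $(x-D,x+D)$. By the FKG inequality, $\Gamma$ is then dominated by two independent uniform bridges. By (T4), their slopes are $O(\ell^{-1/2-\gamma})$, up to a negligible probability.

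The first $\ell$ steps of such a bridge have bounded density with respect to the walk with the same slope, by the local limit theorem. That walk has bounded density with respect to $S$ on the event $|S(\ell)|\le\ell^{1/2+\gamma}$. The complement of this event is negligible. This proves (C.2).

### C.3. The moment bound

The endpoints of $I_x$ move outwards at rate at most $1$. Since $s\ll\ell^2$, Poisson tails allow us to ignore the reservoirs and all $y$ with $|y-x|>\ell^2/2$, even in moments.

If $y\in I_x$, then (C.1) and (5.1) give
$$\Gamma^y(x)-\Gamma^y(y)\le h(x)-h(y)\le2+\ell^\gamma(|y-x|^{1/2}+1).$$
For $|y-x|>D$, this event is negligible. Indeed, (T4) and the bound $\Gamma(z)\ge|z|$ show that the left side is at least $c\min(|y-x|^2/s,|y-x|)$, up to a negligible probability. Moreover, $D^2/s\asymp\ell^{1/2+4\gamma}$ is much larger than $\ell^\gamma\sqrt D$.

If $|y-x|\le D$ and $y\in I_x$, then $\Gamma^y(x+z)-\Gamma^y(x)\ge h(x+z)-h(x)$ for all $z$. By (C.2) and (5.2),
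$$P(y\in I_x)\le C\ell^{-2-15\gamma}.$$

Finally, on $I_x$ we have $\xi(y)=h(x)-\Gamma^y(x)$. By (C.1), the path $y\mapsto\Gamma^y(x)$ is itself a TASEP started from $|y-x|$. Hence (C.2) shows that $\varrho\le\ell^\gamma$, up to a negligible probability. Altogether,
$$M_x(h)\le CD^{2+\gamma}\,\ell^{\gamma(2+2\gamma)}\,\ell^{-2-15\gamma}\le C\ell^{-\gamma}. \qquad ∎$$

## Appendix D. Proof of Lemma 5.2

We use the results of Denisov and Wachtel [DW] for a centered walk $\mathsf Y$ with bounded steps and identity covariance, in a convex cone $\mathcal C\subset\mathbb R^d$. Let $\zeta$ be its exit time. Define $\alpha>0$ by $\alpha(\alpha+d-2)=\lambda_1$, where $\lambda_1$ is the first Dirichlet eigenvalue of the spherical section of $\mathcal C$. Then $P(\zeta>k)\asymp k^{-\alpha/2}$. Given survival, $\mathsf Y_k/\sqrt k$ converges to a law with positive density on $\mathcal C$.

It follows that, for large $k\ge|y|^2$,
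$$P_0(\zeta>k,\ \mathsf Y_k\in y+\mathcal C)\ge ck^{-\alpha/2}.$$
By convexity and the Markov property, for all $n\ge k$,
$$P_y(\zeta>n-k)\le C(k+|y|^2)^{\alpha/2}P_0(\zeta>n). \tag{D.1}$$
For fixed $k$ and $y$, this remains true if the walk has a sufficiently small drift, uniformly in $n$.

Two cones occur, both taken modulo translations along the diagonal.

- The cone $\{x_1,x_2\le x_3\}$ is a wedge of angle $2\pi/3$. Its exponent is $3/2$.
- The cone $\{x_1,x_2\le x_3\le x_4\}$ is the union of $2$ of the $24$ Weyl chambers in dimension $3$. We claim that its exponent $\alpha_*$ exceeds $7/2$.

By the Faber–Krahn inequality on the sphere, it suffices to prove the claim for the cap of area fraction $1/12$. For this it is enough that the Legendre function $P_{7/2}(1-2z)$ be positive for $0\le z\le1/12$. Its hypergeometric series is
$$1-\tfrac{63}4z+\tfrac{3465}{64}z^2-\tfrac{15015}{256}z^3+\cdots,$$
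and all further coefficients are positive. The displayed cubic decreases on $[0,1/12]$ and exceeds $0.029$ at $1/12$. This proves the claim.

We now fix $\gamma\le1/100$ such that $(20+2\alpha_*)\gamma\le\alpha_*-7/2$.

Under $\mathbb Q$, the two sides of $x$ are independent. On each side, $(-g,-g',h)$ is conditioned to stay in the first cone. The additional requirement on the first step has conditional probability bounded below, so we may drop it at the cost of a constant.

By (D.1), for large $N$, an event $\mathcal E$ depending on the first $k$ steps of one side has conditional probability at most
$$CE\big[(k+|\mathsf Y_k|^2)^{3/4};\ \mathcal E,\ \zeta>k\big], \tag{D.2}$$
where the expectation refers to the centered walk. Taking $k=\ell^2$ shows that (5.1), with $r=2$, fails with negligible probability.

Next take $k=\ell$, and include the independent walk $S$ as a fourth coordinate. We may assume that $|\mathsf Y_\ell|\le\ell^{1/2+\gamma}$. The four walks must stay in the second cone, starting at distance $O(\ell^\gamma)$ from its vertex. By (D.1), this has probability at most $C\ell^{\alpha_*\gamma-\alpha_*/2}$.

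Multiplying the contributions of the two sides, we find that the left side of (5.2) has $\mathbb Q$-mean at most
$$C\big(\ell^{3/4+2\gamma}\,\ell^{\alpha_*\gamma-\alpha_*/2}\big)^2\le C\ell^{-2-16\gamma}.$$
Markov's inequality proves the first assertion.

For the second assertion, the centered walks survive for $N/2$ steps with probability $O(N^{-3/4})$. The density of the drifted walks with respect to the centered ones is bounded in every $L^q$, since $a=u/\sqrt N$. Hölder's inequality gives the bound $CN^{-2/3}$. ∎
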